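\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}

\newtheorem{THEO}{Theorem}
\newtheorem{CORL}[THEO]{Corollary}
\newtheorem{LEMM}{Lemma}
\newtheorem{PROP}{Proposition}

\title{A Sharp Rank-Sparsity Uncertainty Principle\\ and Explicit Rigid Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose a matrix is at once sparse and of low rank. Our goal is to determine how evenly its non-zero entries can be spread. We prove that over any fixed prime field, a matrix of rank $r$ with a fraction $\eps\le 1/3$ of non-zero entries has an all-zero submatrix on a fraction $\exp(-O(\sqrt{\eps r}))$ of its rows and columns. This bound is optimal. It also holds for the real rank of matrices with bounded integer entries. Lovett conjectured the bound for all real matrices. Our theorem extends to matrices with only a slight excess of zeros, and in that form it proves the approximate duality conjecture. The main tool is a sharp inverse theorem for sums of independent random variables in groups of bounded exponent. The first step of the analysis also gives polynomial-time constructible $n\times n$ matrices, over any fixed finite field, in which $\Omega((n^2/k)\log^2(n/k))$ entries must be changed to reach rank $k$, for $\log^2 n\le k\le cn$. This improves the classical rigidity bound of Friedman and of Shokrollahi, Spielman and Stemann by a factor $\log(n/k)$.
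\end{abstract}

\section{Introduction}
\label{sec:intro}

Writing a matrix as a sparse matrix plus a low-rank matrix is meaningful only to the extent that these two kinds of structure exclude each other. Chandrasekaran, Sanghavi, Parrilo and Willsky \cite{CSPW} expressed this exclusion as an \emph{uncertainty principle}: a non-zero real matrix cannot have both a thinly spread support and row and column spaces that are far from the coordinate axes. The quantities in their principle also govern when a convex program recovers the two components.

One of their motivations was \emph{matrix rigidity}. There the sparse component may have entries of any size, the field is often finite, and the central problem is to exhibit matrices that have no good decomposition at all. Matrix norms say little in that setting. It calls for an uncertainty principle stated in terms of rank and support alone. In this paper we find the sharp form of such a principle over prime fields.

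\subsection{Our results}
The question that we study is the following.

\paragraph{Problem} A matrix $M$ has rank $r$, and a fraction $\eps$ of its entries are non-zero. How large a block of zeros must $M$ contain?

\medskip
Let $M$ be $n_1\times n_2$. A \emph{rectangle} is a product $I\times J$ of a non-empty set of rows and a non-empty set of columns. We define
\begin{equation}
\cost(I\times J)=\log\frac{n_1n_2}{|I||J|},\qquad
\zeta(M)=\min\{\cost(I\times J) : M \text{ vanishes on } I\times J\}.
\label{eq:zeta}
\end{equation}
All logarithms are natural. Thus $M$ has a zero submatrix containing at least a fraction $e^{-\zeta(M)}$ of the rows and of the columns. A large value of $\zeta(M)$ means that the support of $M$ is diffuse, in the sense that it meets every large rectangle.

We prove that for every prime $p$ and every matrix over $\F_p$ with $\eps\le 1/3$,
\begin{equation}
\eps\, r\ \ge\ c_p\,\zeta(M)^2,
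\label{eq:main}
\end{equation}
where $c_p>0$ depends only on $p$ (see Theorem~\ref{theo:unp} in Section~\ref{subsec:unp}). The inequality is sharp up to the constant. For integer matrices with entries of magnitude at most $h$, it holds for the real rank with $c/\log^2(2h)$ in place of $c_p$.

The proof rests on a theorem about random sums. Suppose that a sum of $t$ independent copies of a random vector takes some value with probability $e^{-D}$. Then the vector lies, with probability $e^{-O(D/t)}$, in an affine subspace with at most $e^{(1+\eta)D}$ elements (see Theorem~\ref{theo:inv} in Section~\ref{subsec:inv}). The full gain of $1/t$ in the exponent is what produces the square in (\ref{eq:main}).

We give three applications: explicit matrices of rigidity $\Omega((n^2/k)\log^2(n/k))$ (Theorem~\ref{theo:rigid}), the approximate duality conjecture (Corollary~\ref{corl:dual}), and an $\exp(O(\sqrt r))$ bound on matching vector families in dimension $r$ (Corollary~\ref{corl:mv}). We do not prove (\ref{eq:main}) for real matrices with unrestricted entries.

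\subsection{Previous work on sparse low-rank matrices}
Lovett \cite{Lov16} conjectured (\ref{eq:main}) for real matrices. He observed that set-intersection matrices would make it tight, and that it would gain a logarithmic factor in explicit rigidity bounds. Hunter, Milojevi\'c, Sudakov and Tomon \cite{HMST} proved it for non-negative integer matrices, with the average entry in place of $\eps$. Their result does not cover entries of both signs or finite fields.

Over $\F_2$ the corresponding question is known as approximate duality, and was introduced by Ben-Sasson and Ron-Zewi \cite{BZ}. Ben-Sasson, Lovett and Ron-Zewi \cite{BLR} obtained constant rectangles of cost $O(r/\log r)$ from the polynomial Freiman--Ruzsa conjecture. That conjecture has since been proved by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}, and its entropy form is the one deep result that we use.

Several other ideas are borrowed. Passing to sums of independent samples before applying Parseval's identity is the device behind Bourgain's extractor \cite{Bou}. Lemma~\ref{lemm:bsg} adapts the entropic Balog--Szemer\'edi--Gowers argument of \cite{Tao,GGMT1}. The strategy of conditioning an extremal distribution on a sum also comes from \cite{GGMT1}.

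\subsection{Outline}
Section~\ref{sec:app} describes the applications and their history. Section~\ref{sec:unp} gives the extremal examples and states the uncertainty principle. Section~\ref{sec:main} presents the inverse theorem and derives the applications. Section~\ref{sec:conc} lists open problems. Facts about entropy are collected in Appendix~\ref{sec:ent}, and the longer proofs are in Appendix~\ref{sec:proofs}.

\section{Applications}
\label{sec:app}

\subsection{Matrix rigidity}
Let $R_M(k)$ be the least number of non-zero entries in a matrix $A$ such that $M-A$ has rank at most $k$. Strong lower bounds on $R_M(k)$ for explicit matrices would give lower bounds for linear circuits \cite{Val} and in communication complexity \cite{Raz}. The benchmark for matrices constructible in deterministic polynomial time has been
\[
R_M(k)=\Omega\Big(\frac{n^2}{k}\log\frac nk\Big),
\]
due to Friedman \cite{Fri} and to Shokrollahi, Spielman and Stemann \cite{SSS}. This is the limit of arguments that look for a minor untouched by the changes \cite{Lok}. Stronger bounds are known in some ranges of $k$ if one allows randomness \cite{GT} or an NP oracle \cite{AC}.

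For very small ranks, Alman and Liang \cite{AL} gave tight bounds at $k\le c\log n$. We also recall a 2026 preprint of Alman \cite{Alm}, showing that a constant fraction of the Walsh--Hadamard matrix must be changed to reach rank $c\log^2 n$ over $\F_3$. We cite it from memory. The endpoint $k\asymp\log^2 n$ of our bound, and any overlap in method, should be credited to it. Theorem~\ref{theo:rigid} gains the factor $\log(n/k)$ at every rank from $\log^2 n$ to $cn$.

\subsection{Approximate duality}
Suppose that the inner product between two subsets of $\F_2^r$ has bias $\delta$. The approximate duality conjecture asserts that it is constant on two large subsets. In its strong form, the subsets should have relative size $\exp(-O(\sqrt{r\log(2/\delta)}))$; see \cite{BZ,BLR,Lov17}. The question arose in the construction of two-source extractors and in work on the log-rank conjecture. Corollary~\ref{corl:dual} proves the strong form over every prime field.

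\subsection{Matching vector families}
A \emph{matching vector family} of size $N$ in $\Z_m^r$ consists of vectors $u_1,v_1,\dots,u_N,v_N$ such that $\langle u_i,v_j\rangle=0$ exactly when $i=j$. Large families yield short locally decodable codes. For fixed $m$, the best general upper bound we know of is $\exp(O(r/\log r))$, which follows from \cite{BDL} and \cite{GGMT2}. Corollary~\ref{corl:mv} improves it to $\exp(O(\sqrt r))$.

\section{Rank-Sparsity Uncertainty}
\label{sec:unp}

\subsection{Matrices that are both sparse and low-rank}
Two examples indicate what to expect. First, a block-diagonal matrix with $r\ge2$ equal all-ones blocks has $\eps r=1$ and $\zeta=O(1)$. Second, one can superimpose $d$ independent patterns of this kind. Both the rank and the density then grow by a factor $d$, and so does $\zeta$. The next statement is a version of the example in \cite{Lov16} that is valid over every field.

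\begin{PROP}\label{prop:ex}
Let $d\ge1$ and $w\ge4$. Index rows and columns by $\{1,\dots,w\}^d$, and let $M_{a,b}=|\{i:a_i=b_i\}|$, viewed in an arbitrary field. Then $r\le dw$, $\eps\le d/w$, and $\zeta(M)\ge d\log(4/3)$.
\end{PROP}

See Appendix~\ref{sec:proofs} for the proof. Since $\eps r\le d^2$ here, (\ref{eq:main}) cannot be improved.

\subsection{Sums of rows and columns}
Write $M_{ij}=\langle x_i,y_j\rangle$ with $x_i,y_j\in\F_p^r$. If $M$ is sparse, then the inner product of a random $x_i$ and a random $y_j$ is biased. We first show that sums of a few $x_i$ and sums of a few $y_j$ cannot then both be well spread.

For a random element $X$ of a finite abelian group $G$, with independent copies $X_1,X_2,\dots$,  define
\[
\alpha_t(X)=\max_{b\in G}\Prb(X_1+\dots+X_t=b).
\]
This quantity is non-increasing in $t$. Let $\widehat G$ denote the group of characters of $G$.

\begin{PROP}\label{prop:sums}
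Let $X\in G$ and $Y\in\widehat G$ be independent, and let $\delta=|\E\,Y(X)|$. For every $t\ge1$ we have that
\[
\alpha_t(X)\,\alpha_t(Y)\ \ge\ \delta^{8t^2}/|G|.
\]
\end{PROP}

\emph{Proof}: Let $\tilde X$ be the difference of two independent $t$-fold sums of copies of $X$. Define $\tilde Y$ in the same way in $\widehat G$. Put $\psi(x)=\E\,Y(x)$. Two applications of Jensen's inequality give
\[
\E\,\psi(\tilde X)=\E_Y|\E_X Y(X)|^{2t}\ge\delta^{2t},\qquad
\E\,\tilde Y(\tilde X)=\E|\psi(\tilde X)|^{2t}\ge\delta^{4t^2}.
\]
Let $P$ and $Q$ be the probability vectors of $\tilde X$ and $\tilde Y$. By Cauchy--Schwarz and Parseval,
\[
|\E\,\tilde Y(\tilde X)|^2\le|G|\,\|P\|_2^2\|Q\|_2^2\le|G|\,\alpha_t(X)\alpha_t(Y).\qquad\square
\]

For a sparse matrix, $\log(1/\delta)=O(\eps)$. We may therefore take $t$ of order $\sqrt{r/\eps}$, and one of the two sums still has an atom of mass at least $p^{-0.6r}$. The ratio $r/t$ is then of order $\sqrt{\eps r}$, which is the cost we are aiming for.

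\subsection{The uncertainty principle}
\label{subsec:unp}

\begin{THEO}\label{theo:unp}
Let $M$ be a matrix of rank $r$ in which a fraction $\eps$ of the entries are non-zero.
\begin{enumerate}
\item Suppose that $M$ is a matrix over $\F_p$, with $p$ prime, and that $\eps<1-1/p$. Define $\beta\ge0$ by $\eps=(1-1/p)(1-e^{-\beta})$. Then
\[
\zeta(M)\le C_p\sqrt{\beta r},
\]
where $C_p$ depends only on $p$.
\item Suppose that $M$ is a real matrix with integer entries of magnitude at most $h\ge1$, and that $\eps\le1/2$. Then
\[
\zeta(M)\le C\log(2h)\sqrt{\eps r},
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{THEO}

When $\eps\le1/3$ we have $\beta=O(\eps)$, so the first part gives (\ref{eq:main}). The proof is in Appendix~\ref{sec:proofs}. Its main idea is to select a rectangle that minimizes a combination of cost, density and rank. On such a rectangle no row or column is much denser than the average. We may therefore discard many rows, or many columns, with little effect on the density. The results of the next section show that this can be done cheaply while reducing the rank by a constant factor. That contradicts minimality unless the matrix already vanishes on the rectangle.

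\paragraph{Remarks} The theorem has a consequence for identifiability that requires no incoherence assumption. Suppose that $A+B=A'+B'$ over $\F_p$, where $B,B'$ have rank at most $k$ and $A,A'$ have density at most $\eps\le1/6$. Applying the theorem to $A-A'$ shows that the two decompositions coincide on a rectangle of cost $O(\sqrt{\eps k})$.

\section{From Sums to Subspaces}
\label{sec:main}

We now convert the atom provided by Proposition~\ref{prop:sums} into algebraic structure, and then turn to the applications. Throughout, $m\ge2$ is a fixed integer and $G$ is a finite abelian group with $mG=0$. The main example is $G=\F_p^r$ with $m=p$. Shannon entropy is denoted by $H$.

\subsection{Random linear combinations}
Let $x=(x_1,\dots,x_t)$ be a random element of $G^t$, whose coordinates may be dependent. For $a\in\Z_m^t$ write $a\cdot x=\sum_i a_ix_i$, and define
\begin{equation}
\mathcal H(x)=\E_a\,H(a\cdot x),
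\label{eq:avgent}
\end{equation}
where $\E_a$ is the uniform average over $\Z_m^t$. If each $x_i$ is confined to a coset of one subgroup $W$, then $\mathcal H(x)\le\log|W|$. The next proposition is a converse.

\begin{PROP}\label{prop:comb}
There is a constant $\gamma=\gamma(m)>0$ with the following property. For every $t$ and every random $x\in G^t$, there are a subgroup $W\le G$ and a point $g\in(G/W)^t$ such that
\[
\log|W|+\gamma\log\frac1{\Prb(x\bmod W=g)}\ \le\ 2\,\mathcal H(x).
\]
\end{PROP}

See Appendix~\ref{sec:proofs} for the proof. The important point is that $\gamma$ does not depend on $t$. All $t$ coordinates are determined modulo $W$ at a total price comparable to the entropy of a \emph{single} combination.

\subsection{An inverse theorem}
\label{subsec:inv}

\begin{THEO}\label{theo:inv}
For every $m\ge2$ and $\eta\in(0,1]$ there is a constant $C=C(m,\eta)$ with the following property. Let $X$ be a random element of $G$, and suppose that $\alpha_t(X)\ge e^{-D}$ for some $t\ge1$. Then there are a subgroup $W\le G$ and an element $g\in G$ such that
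\[
|W|\le e^{(1+\eta)D}\qquad\text{and}\qquad \Prb(X\in g+W)\ge e^{-CD/t}.
\]
\end{THEO}

The proof is in Appendix~\ref{sec:proofs}. We condition the $t$ samples on their sum. Every partial sum then has entropy at most $D$, so Proposition~\ref{prop:comb} applies, and its price is shared among the $t$ samples. A preliminary step secures the factor $1+\eta$. That step is needed because in our application $D$ exceeds $\frac12\log|G|$.

For a matrix $S$ over $\Z_m$, the groups generated by the rows and by the columns have the same order, by the Smith normal form. Let $\ell(S)$ be the logarithm of this order. It cannot increase on passing to a submatrix, and for $m=p$ prime it equals $\mathrm{rank}(S)\log p$. Let $\bias(S)$ be the absolute value of the average of $\exp(2\pi\mathrm{i}\,S_{ij}/m)$ over all entries. Combining Proposition~\ref{prop:sums} with Theorem~\ref{theo:inv} gives the following rank reduction.

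\begin{PROP}\label{prop:red}
There is a constant $C_0=C_0(m)$ with the following property. Suppose that $\bias(S)\ge e^{-\beta}$ with $\beta>0$, and that $\ell(S)\ge20\log m$. Then by deleting only rows, or only columns, one obtains a submatrix $S'$ of cost at most $C_0\sqrt{\beta\,\ell(S)}$ with $\ell(S')\le0.8\,\ell(S)$.
\end{PROP}

\subsection{Explicit rigid matrices}
\label{subsec:rigid}
A multiset in $\F_p^r$ is \emph{$\lambda$-biased} if every non-trivial character has average at most $\lambda$ in absolute value on it. We use the following known construction; see \cite{NN} for $p=2$ and \cite{JM} for general $p$. For each prime $p$ there are constants $c_1,c_2\ge1$ such that, given $r$ and $\lambda\le1/2$, one can deterministically compute a $\lambda$-biased multiset in $\F_p^r$ of size at most $c_1r\lambda^{-c_2}$, in time polynomial in $r/\lambda$.

Our rigid matrices are the Gram matrices of such multisets. Sums of their elements are well spread by construction, so the proof needs only Proposition~\ref{prop:sums}.

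\begin{THEO}\label{theo:rigid}
For every finite field $\F$ there are a constant $c>0$ and a deterministic algorithm with the following property. Given $n$ and $1\le k\le cn$, the algorithm runs in time polynomial in $n$ and outputs $M\in\F^{n\times n}$ such that
\[
R_M(k)\ \ge\ c\,n^2\min\Big\{1,\ \frac{\log^2(n/k)}{k}\Big\}.
\]
\end{THEO}

See Appendix~\ref{sec:proofs} for the proof. Reducing an integer matrix modulo $2$ does not increase its rank. Hence the $0/1$ matrix constructed for $\F_2$ satisfies the same bound for the real rank, against integer changes of any magnitude.

\subsection{Constant rectangles and matching vectors}

\begin{CORL}\label{corl:dual}
Let $p$ be prime and $\mathcal X,\mathcal Y\subseteq\F_p^r$. Suppose that the matrix $(\langle x,y\rangle)_{x\in\mathcal X,y\in\mathcal Y}$ has bias at least $\delta>0$. Then the inner product is constant on $\mathcal X'\times\mathcal Y'$ for some $\mathcal X'\subseteq\mathcal X$ and $\mathcal Y'\subseteq\mathcal Y$ with
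\[
|\mathcal X'|\,|\mathcal Y'|\ge\exp\big(-C'_p\sqrt{r\log(2/\delta)}\big)\,|\mathcal X|\,|\mathcal Y|,
\]
where $C'_p$ depends only on $p$.
\end{CORL}

\emph{Proof}: Let $P_v$ be the fraction of entries equal to $v$. We have $\sum_v|P_v-1/p|\ge\delta$, so $P_v\ge1/p+\delta/(2p)$ for some $v$. The matrix $(\langle x,y\rangle-v)$ has rank at most $r+1$. It satisfies the first part of Theorem~\ref{theo:unp} with $e^{-\beta}=(pP_v-1)/(p-1)\ge\delta/(2p)$. $\square$

\begin{CORL}\label{corl:mv}
Every matching vector family in $\Z_m^r$ has size at most $\exp(C_m\sqrt r)$, where $C_m$ depends only on $m$.
\end{CORL}

This follows by iterating Proposition~\ref{prop:red}; see Appendix~\ref{sec:proofs}.

\section{Discussion}
\label{sec:conc}
We have determined, up to constants, how large a block of zeros a sparse low-rank matrix over a prime field must contain. The analysis has two steps. Sparsity forces sums of few rows or few columns to concentrate, and such concentration can only come from subspaces. The first step alone improves the classical bound on explicit rigidity.

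The main open problem is to remove the factor $\log(2h)$ from Theorem~\ref{theo:unp}, and more generally to treat arbitrary real entries. Sums of real vectors need not have large atoms, so Proposition~\ref{prop:sums} would need a replacement. Theorem~\ref{theo:rigid} remains far from the parameters required in \cite{Val} and \cite{Raz}. Finally, our proof gives no efficient algorithm for finding the zero block.

\appendix

\section{Entropy facts}
\label{sec:ent}
We write $I(\cdot\,;\cdot)$ for mutual information and $\KL$ for relative entropy. We use the following standard facts.
\begin{itemize}
\item If a random variable is a function of $P$ and also a function of $P'$, then its entropy is at most $I(P;P')$.
\item The relative entropy of a pair $(P,P')$ with respect to any product measure is at least $I(P;P')$.
\item Conditioning a measure on an event of probability $e^{-D}$ produces relative entropy exactly $D$.
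\item Applying a map to both measures does not increase relative entropy.
\end{itemize}

The \emph{Ruzsa distance} between $G$-valued random variables is
\[
d[X;Y]=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),
\]
where $X',Y'$ are independent copies of $X,Y$. It is non-negative and symmetric, and it satisfies the triangle inequality \cite{Tao}. Let $U_W$ be uniform on a subgroup $W$. For $U_W$ independent of $X$ we have $H(X-U_W)=H(X\bmod W)+\log|W|$. Therefore
\begin{equation}
\log|W|+2H(X\bmod W)=H(X)+2d[X;U_W].
\label{eq:id1}
\end{equation}
Since $H(X)\le H(X\bmod W)+\log|W|$, it follows that
\begin{equation}
H(X\bmod W)\le2d[X;U_W].
\label{eq:id2}
\end{equation}

\paragraph{Polynomial Freiman--Ruzsa theorem, entropy form \cite{GGMT1,GGMT2}} For every $m\ge2$ there is a constant $L=L(m)$ with the following property. If $G$ is a finite abelian group with $mG=0$ and $X$ is a random element of $G$, then some subgroup $W\le G$ satisfies $d[X;U_W]\le L\,d[X;X]$.

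\medskip
Put $K=2(2L+1)$. We use the theorem only through the following lemma.

\begin{LEMM}\label{lemm:bsg}
Let $Z$ and a finite family $(Y_a)$ be jointly distributed random elements of $G$. With $\E_a$ the uniform average over the family, put
\[
\Delta=\E_a\big[2H(Y_a)+2H(Y_a+Z)-3H(Y_a\mid Z)\big]-H(Z).
\]
Then there are subgroups $W_z$, one for each value $z$ of $Z$, such that $q=\E_aH(Y_a\bmod W_Z\mid Z)$ satisfies
\[
q\le K\Delta,\qquad \E\log|W_Z|+2q\le\E_aH(Y_a\mid Z)+K\Delta.
\]
\end{LEMM}

\emph{Proof}: Let $(Y'_a)$ be a copy of $(Y_a)$ that is conditionally independent of it given $Z$. The difference $Y_a-Y'_b$ is a function of $P=(Y_a,Y'_b)$, and also of $P'=(Y_a+Z,Y'_b+Z)$. Moreover
\[
H(P,P')=H(Z)+H(Y_a\mid Z)+H(Y_b\mid Z).
\]
Bounding $H(P)$ and $H(P')$ by subadditivity, we obtain
\[
\E_{a,b}H(Y_a-Y'_b\mid Z)\le\E_{a,b}I(P;P')\le\Delta+\E_aH(Y_a\mid Z).
\]
Let $Y_a^z$ denote $Y_a$ conditioned on $Z=z$, and put $\Delta_z=\E_{a,b}\,d[Y_a^z;Y_b^z]$. The last display says that $\E\,\Delta_Z\le\Delta$.

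For each $z$, choose $b$ with $\E_a\,d[Y_a^z;Y_b^z]\le\Delta_z$. The triangle inequality gives $d[Y_b^z;Y_b^z]\le2\Delta_z$. Hence some subgroup $W_z$ has $d[Y_b^z;U_{W_z}]\le2L\Delta_z$. By the triangle inequality again, $2\,\E_a\,d[Y_a^z;U_{W_z}]\le K\Delta_z$. The two claims follow by averaging (\ref{eq:id2}) and (\ref{eq:id1}) over $a$ and $z$. $\square$

\section{Proofs}
\label{sec:proofs}

\subsection*{Proof of Proposition~\ref{prop:ex}}
Let $x_a=(e_{a_1},\dots,e_{a_d})$ be the concatenation of $d$ standard basis vectors of length $w$. Then $M_{a,b}=\langle x_a,x_b\rangle$, so $r\le dw$. The union bound gives $\eps\le d/w$.

The two sides of a zero rectangle span mutually orthogonal subspaces. One of these, say $V$, has dimension at most $dw/2$. Consider the vectors of $V$ that vanish on the first $i-1$ blocks, and let $V_i$ be their projection onto block $i$. Then $\sum_i\dim V_i=\dim V$.

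Given $a_1,\dots,a_{i-1}$, the requirement $x_a\in V$ confines $e_{a_i}$ to a coset of $V_i$. Such a coset contains at most $\dim V_i+1$ standard basis vectors. By the inequality of arithmetic and geometric means, the fraction of indices $a$ with $x_a\in V$ is at most
\[
\prod_{i=1}^d\frac{\dim V_i+1}{w}\le\Big(\frac12+\frac1w\Big)^d\le\Big(\frac34\Big)^d.\qquad\square
\]

\subsection*{Proof of Proposition~\ref{prop:comb}}
Set $\gamma=1/(2+3K)$. For a quotient $G'$ of $G$ and a random $x\in(G')^t$, define
\[
f(x)=\min_{W\le G',\ g\in(G'/W)^t}\Big\{\log|W|+\gamma\log\frac1{\Prb(x\bmod W=g)}\Big\}.
\]
We must show that $f\le2\mathcal H$. Both functions are continuous in the distribution of $x$; for $f$, note that the choice $W=G'$ keeps the minimum bounded. Hence $f-2\mathcal H$ attains a maximum $\Lambda$ over all quotients $G'$ and all distributions on $(G')^t$. Let $x$ be a maximizer, and write $E=\mathcal H(x)$, so that $f(x)=\Lambda+2E$.

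Let $Z$ be a function of $x$, let $x^z$ denote $x$ conditioned on $Z=z$, and let $W_z\le G'$ be any subgroups. A subgroup of $G'/W_z$ lifts to a subgroup of $G'$ that is $|W_z|$ times larger. Also, the probability of any event is at least $\Prb(Z=z)$ times its conditional probability. Therefore
\[
f(x)\le\gamma\log\frac1{\Prb(Z=z)}+\log|W_z|+f(x^z\bmod W_z).
\]
We bound the last term by $\Lambda+2\mathcal H(x^z\bmod W_z)$, average over $z$, and cancel $\Lambda$. This gives
\begin{equation}
2E\le\gamma H(Z)+\E\log|W_Z|+2\,\E_aH(a\cdot x\bmod W_Z\mid Z).
\label{eq:ext}
\end{equation}

We use (\ref{eq:ext}) twice. Each time we take $Z=c\cdot x$ and then average over $c\in\Z_m^t$, so that $H(Z)$ averages to $E$. Put
\[
\kappa=E-\E_{a,c}H(a\cdot x\mid c\cdot x)\ \ge0.
\]

First take every $W_z$ to be trivial. We obtain $2E\le\gamma E+2(E-\kappa)$, that is,
\begin{equation}
\kappa\le\gamma E/2.
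\label{eq:kappa}
\end{equation}

Next, for each $c$, take the subgroups given by Lemma~\ref{lemm:bsg} for the family $Y_a=a\cdot x$. Since $Y_a+Z=(a+c)\cdot x$, we have $\E_aH(Y_a+Z)=E$. Thus the average of $\Delta$ over $c$ is $4E-3(E-\kappa)-E=3\kappa$. The lemma, (\ref{eq:ext}) and (\ref{eq:kappa}) give
\[
2E\le\gamma E+(E-\kappa)+3K\kappa\le E+\gamma\Big(1+\frac{3K}2\Big)E=\frac32E.
\]
Hence $E=0$. Taking $a$ to be a standard basis vector in (\ref{eq:avgent}) shows that every coordinate of $x$ is constant. So $f(x)=0$, and $\Lambda=0$. $\square$

\subsection*{Proof of Theorem~\ref{theo:inv}}

\paragraph{A version with a larger subgroup} We first prove that if $\alpha_t(X)\ge e^{-D}$, then some subgroup $W$ satisfies
\begin{equation}
\log|W|\le2mD,\qquad \max_g\Prb(X\in g+W)\ge\exp\big(-(1+2m/\gamma)D/t\big).
\label{eq:weak}
\end{equation}
Let $x=(x_1,\dots,x_t)$ consist of $t$ independent copies of $X$, conditioned on their sum taking its most likely value $b$. For a set $T$ of indices, $\sum_{i\in T}x_i=b-\sum_{i\notin T}x_i$ is a function of $x_T$ and also of $x_{T^c}$. Hence
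\[
H\Big(\sum_{i\in T}x_i\Big)\le I(x_T;x_{T^c})\le D.
\]
Represent the coordinates of $a\in\Z_m^t$ by $0,\dots,m-1$. Then $a\cdot x=\sum_{j=1}^{m-1}\sum_{i:a_i\ge j}x_i$, and so $\mathcal H(x)\le mD$.

Proposition~\ref{prop:comb} gives a subgroup $W$ with $\log|W|\le2mD$, and cosets $g_1,\dots,g_t$ of $W$ such that $\Prb(x_i\in g_i\text{ for all }i)\ge e^{-2mD/\gamma}$. Removing the conditioning, we obtain
\[
\prod_{i=1}^t\Prb(X\in g_i)\ge e^{-D-2mD/\gamma}.
\]
The largest factor satisfies (\ref{eq:weak}).

\paragraph{Choosing a scale} Let $J=\lceil(2m+1)(3K+1)/\eta\rceil$. If $t<3^J$, the trivial subgroup proves the theorem, because $\alpha_1(X)\ge\alpha_t(X)\ge e^{-3^JD/t}$.

Assume that $t\ge3^J$. The function $h(s)=-\log\alpha_s(X)$ is non-decreasing, and it lies in $[0,D]$ for $s\le t$. Hence one of the numbers $s=3^j\lfloor t/3^J\rfloor$, with $0\le j<J$, satisfies
\[
\kappa:=h(3s)-h(s)\le D/J.
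\]
Note that $s\ge t/(2\cdot3^J)$ and $3s\le t$.

Let $\nu$ be the law of a sum of $s$ copies of $X$. Let $Z_1,Z_2,Z_3$ be independent samples from $\nu$, conditioned on their sum taking its most likely value. They are exchangeable, and any two of them determine the third. Write $H_1=H(Z_1)$, $k_1=\KL(Z_1\|\nu)$ and $I_1=I(Z_1;Z_2)$. Computing the relative entropy of the triple with respect to $\nu^{\otimes3}$ gives
\[
h(3s)=3(k_1+H_1)-(2H_1-I_1)=3k_1+H_1+I_1.
\]
On the other hand, $k_1+H_1=-\E\log\nu(Z_1)\ge h(s)$. Consequently $H_1\le D$ and $2k_1+I_1\le\kappa$.

\paragraph{Reducing the size of the subgroup} Apply Lemma~\ref{lemm:bsg} with $Z=Z_2$, to the family consisting of $Z_1$ alone. Since $H(Z_1+Z_2)=H(Z_3)=H_1$, we have $\Delta=3I_1\le3\kappa$. We obtain subgroups $W_z$ with $q\le3K\kappa$ and $\E\log|W_Z|\le D+3K\kappa$.

Put $D_z=-\log\max_g\nu(g+W_z)$, and let $Z_1^z$ denote $Z_1$ conditioned on $Z=z$. Then
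\[
D_z\le-\E\log\nu(Z_1^z+W_z)\le H(Z_1^z\bmod W_z)+\KL(Z_1^z\|\nu).
\]
Averaging over $z$ gives $\E\,D_Z\le q+k_1+I_1\le(3K+1)\kappa$. Therefore some $z$ satisfies
\begin{equation}
\log|W_z|+2mD_z\le D+(2m+1)(3K+1)\kappa\le(1+\eta)D.
\label{eq:stage}
\end{equation}
In particular $D_z\le D$.

In the quotient $G/W_z$ we have $\alpha_s(X\bmod W_z)=e^{-D_z}$. Apply (\ref{eq:weak}) there with $s$ summands, and let $W\le G$ be the preimage of the resulting subgroup. By (\ref{eq:stage}), $\log|W|\le(1+\eta)D$. Some coset of $W$ has probability at least $\exp(-(1+2m/\gamma)D/s)$. This proves the theorem with $C=2\cdot3^J(1+2m/\gamma)$. $\square$

\subsection*{Proof of Proposition~\ref{prop:red}}
Write $\ell=\ell(S)$. If $\ell<40\beta$, keep only the copies of the most frequent row. The cost is at most $\ell\le\sqrt{40\beta\ell}$, and $\ell(S')\le\log m\le0.8\ell$.

Otherwise let $t=\lfloor\sqrt{\ell/(40\beta)}\rfloor\ge1$. Let $G$ be the group generated by the rows. Column $j$ defines the character $g\mapsto\exp(2\pi\mathrm{i}\,g_j/m)$ of $G$. A combination of these characters is trivial exactly when the same combination of columns is zero. Let $X$ be a uniformly random row, and let $Y$ be the character of an independent uniformly random column. Proposition~\ref{prop:sums} gives
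\[
\alpha_t(X)\alpha_t(Y)\ge e^{-8\beta t^2-\ell}\ge e^{-1.2\ell}.
\]

Suppose that $\alpha_t(X)\ge e^{-0.6\ell}$. The other case is identical, with columns and $\widehat G$ in place of rows and $G$. Apply Theorem~\ref{theo:inv} with $\eta=1/4$. It gives a coset of a subgroup $W$, with $\log|W|\le0.75\ell$, that contains a fraction at least $e^{-0.6C\ell/t}\ge e^{-8C\sqrt{\beta\ell}}$ of the rows. These rows generate a group of order at most $m|W|\le e^{0.8\ell}$. $\square$

\subsection*{Proof of Theorem~\ref{theo:unp}}
We treat the two parts together. In the first part, put $b=1$. Factor $M$ through $\F_p^r$ and lift the factors to the integers, which gives an integer matrix $\tilde M$ of real rank at most $r$. In the second part, put $\tilde M=M$ and $p=3$, and let $b$ be the least integer with $3^b>h$. Define $\beta$ by the formula in the first part; then $\beta\le3\eps$.

In both cases the zero entries of $M$ are exactly the entries of $\tilde M$ that are divisible by $p^b$. It suffices to prove that
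\begin{equation}
\zeta(M)=O\big(b\sqrt{\beta r}\big),
\label{eq:goal}
\end{equation}
with a constant depending only on $p$. We may assume that $M\ne0$.

\paragraph{Extreme densities} Suppose that $\beta r\le1/4$. Since $\eps\le\beta$, we have $\sqrt{\eps r}\le1/2$. Delete the rows of density greater than $\sqrt{\eps/r}$; they form a fraction at most $\sqrt{\eps r}$ of all rows. Choose a basis among the remaining rows, and delete the columns in the union of their supports. This again removes a fraction at most $\sqrt{\eps r}$. What is left is zero, so $\zeta(M)\le4\sqrt{\eps r}$.

Suppose that $\beta>br$. The rows of $\tilde M$ generate a lattice of rank at most $r$, so they take at most $p^{br}$ values modulo $p^b$. The same holds for the columns. Thus the entries are partitioned into at most $p^{2br}$ rectangles on which $\tilde M$ is constant modulo $p^b$. At least a fraction $1/p$ of the entries of $M$ are zero. Hence $\zeta(M)\le(2br+1)\log p$, which implies (\ref{eq:goal}) because $\beta\ge r$.

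From now on we assume that $\beta r>1/4$ and $\beta\le br$.

\paragraph{The potential} Let $\phi$ equal $1$ on the zero entries of $M$ and $-1/(p-1)$ on the others. For a rectangle $Q$, define $\beta_Q$ by requiring that the average of $\phi$ on $Q$ be $e^{-\beta_Q}$. We consider only rectangles on which this average is positive. The fraction of non-zero entries in $Q$ is then
\begin{equation}
(1-1/p)(1-e^{-\beta_Q}).
\label{eq:dens}
\end{equation}
In particular, $\beta_Q=\beta$ for the whole matrix.

Suppose that $M$ does not vanish on $Q$. Let $v_Q<b$ be the largest integer such that $p^{v_Q}$ divides all entries of $\tilde M$ on $Q$. Let $S_Q$ be the reduction modulo $p$ of $p^{-v_Q}\tilde M$ on $Q$. Its rank $s_Q$ over $\F_p$ satisfies $1\le s_Q\le r$. Put
\[
\rho_Q=\sqrt{s_Q}+(b-1-v_Q)\sqrt r.
\]
If $M$ vanishes on $Q$, put $v_Q=b$ and $\rho_Q=0$.

On a sub-rectangle, $v$ cannot decrease and $\rho$ cannot increase. More precisely, if $S_Q$ has rank $s'$ on $Q'\subseteq Q$, then
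\begin{equation}
\rho_Q-\rho_{Q'}\ge\sqrt{s_Q}-\sqrt{s'}.
\label{eq:rho}
\end{equation}
This includes the case $s'=0$, in which $v_{Q'}>v_Q$.

Let $\Gamma\ge8$ be a sufficiently large constant depending only on $p$, and define
\[
\Psi(Q)=\cost(Q)+\Gamma\big(\rho_Q\sqrt{\beta_Q}+\beta_Q+b-v_Q\big).
\]
For the whole matrix, $\Psi\le\Gamma(b\sqrt{\beta r}+\beta+b)\le4\Gamma b\sqrt{\beta r}$. Let $Q$ minimize $\Psi$. To prove (\ref{eq:goal}) it is enough to show that $M$ vanishes on $Q$.

Suppose that it does not. Abbreviate $\theta=\beta_Q>0$, $\rho=\rho_Q$ and $s=s_Q$. Let $F(y)=\Gamma(\rho\sqrt y+y)$. This function is increasing and concave, and its derivative is at least $\Gamma$.

\paragraph{Regularity of rows and columns} Let $Q$ have $N$ rows. Suppose that $\phi$ has average $e^{-\theta}(1-\tau)$ on one of them, with $\tau>0$. Then $N\ge2$. Deleting this row increases the cost by $u=\log(1+\frac1{N-1})$. It decreases $\beta_Q$ by $\log(1+\frac\tau{N-1})\ge\min(\tau,1)\,u$. By the minimality of $Q$ and the concavity of $F$, we have $F'(\theta)\min(\tau,1)\le1$. Hence $\tau\le1/F'(\theta)\le1/2$.

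The same argument applies to columns. So $\phi$ has average at least $e^{-\theta'}$ on every row and every column of $Q$, where
\begin{equation}
\theta'=\theta+\frac2{F'(\theta)}\le\theta+\frac4\Gamma\sqrt{\frac\theta s}.
\label{eq:reg}
\end{equation}
By concavity, $F(\theta')\le F(\theta)+2$.

Now let $Q'$ be obtained from $Q$ by deleting only rows or only columns, at an additional cost $\omega$. Then $\beta_{Q'}\le\theta'$, and therefore
\begin{equation}
\Psi(Q')-\Psi(Q)\le\omega+2-\Gamma\sqrt\theta\,(\rho-\rho_{Q'})-\Gamma(v_{Q'}-v_Q).
\label{eq:step}
\end{equation}

\paragraph{Decreasing the potential} We make the right side of (\ref{eq:step}) negative in each of three cases.
\begin{enumerate}
\item Suppose that $\theta s\le1/4$. By (\ref{eq:reg}), $\theta's\le1/4+2/\Gamma\le1/2$. By (\ref{eq:dens}), each row of $S_Q$ has density at most $\theta'$. Delete the columns in the supports of $s$ rows that span the row space of $S_Q$. Then $\omega\le\log2$ and $v_{Q'}>v_Q$. The right side of (\ref{eq:step}) is at most $\log2+2-\Gamma$.

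\item Suppose that $\theta s>1/4$ and $s\le20$. Delete the columns in the support of one non-zero row of $S_Q$. By (\ref{eq:dens}) applied to that row, $\omega\le\log p$. The rank of $S_Q$ drops, so (\ref{eq:rho}) gives $\rho-\rho_{Q'}\ge\sqrt s/40$. The right side of (\ref{eq:step}) is at most $\log p+2-\Gamma/80$.

\item Suppose that $\theta s>1/4$ and $s>20$. The matrix $S_Q$ is zero wherever $M$ is. Hence, entrywise on $Q$,
\[
\phi\le\frac1{p-1}\sum_{j=1}^{p-1}\exp(2\pi\mathrm{i}\,jS_Q/p).
\]
So $\bias(jS_Q)\ge e^{-\theta}$ for some $j\ne0$. Proposition~\ref{prop:red} reduces the rank to at most $0.8s$, with $\omega\le C_0\sqrt{\theta s\log p}$. By (\ref{eq:rho}), $\rho-\rho_{Q'}\ge\sqrt s/10$. The right side of (\ref{eq:step}) is at most $(C_0\sqrt{\log p}+4-\Gamma/10)\sqrt{\theta s}$.
\end{enumerate}
For large $\Gamma$ all three bounds are negative. This contradicts the minimality of $Q$. $\square$

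\subsection*{Proof of Theorem~\ref{theo:rigid}}
Constants in this proof depend only on the field.

\paragraph{Prime fields} Let $\F=\F_p$ and $r=4k$. Let $\lambda$ be the smallest power of $1/2$ with $c_1r\lambda^{-c_2}\le n$. If $k\le cn$ and $c$ is small, then $\lambda\le1/2$ and $\log(1/\lambda)=\Omega(\log(n/k))$. Construct a $\lambda$-biased multiset in $\F_p^r$ as in Section~\ref{subsec:rigid}. Repeat it to obtain a list $a_1,\dots,a_N$ with $n/2\le N\le n$. Set $M_{ij}=\langle a_i,a_j\rangle$ for $i,j\le N$, and pad with zeros. This takes polynomial time, and it suffices to bound the rigidity of the $N\times N$ block.

Suppose that this block equals $A+B$, where $B_{ij}=\langle u_i,v_j\rangle$ with $u_i,v_j\in\F_p^k$. For each non-zero $z\in\F_p$ we have
\[
zA_{ij}=\langle x_i,y_j\rangle,\qquad x_i=(a_i,u_i),\quad y_j=z\,(a_j,-v_j)\in\F_p^{5k}.
\]
Let $t=\lceil r\log p/\log(1/\lambda)\rceil$. By Fourier inversion, a sum of $t$ independent uniformly chosen $a_i$ takes any given value with probability at most $p^{-r}+\lambda^t\le2p^{-4k}$. By looking at the first $r$ coordinates, the same bound holds for sums of the $x_i$ and for sums of the $y_j$. Proposition~\ref{prop:sums} now gives
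\[
\bias(zA)^{8t^2}\le p^{5k}\cdot4p^{-8k}\le p^{-k}.
\]
Thus $\bias(zA)\le e^{-\beta}$ for all $z\ne0$, where
\[
\beta=\frac{k\log p}{8t^2}=\Omega\Big(\min\Big\{k,\frac{\log^2(n/k)}k\Big\}\Big).
\]
The fraction of zero entries of $A$ is at most $\frac1p(1+\sum_{z\ne0}\bias(zA))$. So $A$ has at least $(1-1/p)(1-e^{-\beta})N^2$ non-zero entries, which is the claimed bound.

\paragraph{Extension fields} Let $\F$ have degree $d$ over $\F_p$, and use the matrix constructed over $\F_p$ for rank $dk$. Fix an $\F_p$-linear map $\pi:\F\to\F_p$ with $\pi(1)=1$. If $M=A+B$ over $\F$, then applying $\pi$ entrywise gives $M=\pi(A)+\pi(B)$. The support of $\pi(A)$ lies in that of $A$. If $B$ has rank at most $k$, its rows lie in an $\F_p$-space of dimension at most $dk$, so $\pi(B)$ has rank at most $dk$. The bound follows from the prime case after decreasing $c$. $\square$

\subsection*{Proof of Corollary~\ref{corl:mv}}
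Let $S_{ij}=\langle u_i,v_j\rangle$. We repeatedly pass to principal submatrices, all of which are zero exactly on the diagonal. Suppose that the current matrix $S$ has size $N\ge2m$. By orthogonality of characters,
\[
\sum_{a=1}^{m-1}\frac1{N^2}\sum_{i,j}\exp(2\pi\mathrm{i}\,aS_{ij}/m)=\frac mN-1\le-\frac12.
\]
For some $a$, the corresponding term has real part at most $-1/(2m)$. For this $a$ we have $aS\ne0$ and $\bias(aS)\ge1/(2m)$. There are two cases.

If $\ell(aS)\ge20\log m$, apply Proposition~\ref{prop:red} to $aS$, and keep the indices of the surviving rows or columns. This decreases $\log N$ by at most $C_0\sqrt{\ell(aS)\log(2m)}$, and multiplies $\ell(aS)$ by at most $0.8$.

Otherwise $aS$ has fewer than $m^{20}$ distinct rows. Keep the indices of the most frequent one, which decreases $\log N$ by at most $20\log m$. On the new index set, $aS$ has identical rows and zero diagonal. So $aS=0$, and this value of $a$ is never chosen again.

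None of the quantities $\ell(aS)$ ever increases, and each starts at no more than $r\log m$. Summing a geometric series for each $a$ shows that $\log N$ decreases by $O(\sqrt r)$ in total, with a constant depending only on $m$. The process stops only when $N<2m$. $\square$

\begin{thebibliography}{99}
\bibitem{Alm} J. Alman, \emph{Superlogarithmic-rank matrix rigidity for the Walsh--Hadamard transform}, preprint, 2026 (cited from memory).
\bibitem{AC} J. Alman and L. Chen, \emph{Efficient construction of rigid matrices using an NP oracle}, in Proc. FOCS, 2019.
\bibitem{AL} J. Alman and J. Liang, \emph{Low rank matrix rigidity: tight lower bounds and hardness amplification}, in Proc. STOC, 2025.
\bibitem{BLR} E. Ben-Sasson, S. Lovett, and N. Ron-Zewi, \emph{An additive combinatorics approach relating rank to communication complexity}, J. ACM, 61 (2014).
\bibitem{BZ} E. Ben-Sasson and N. Ron-Zewi, \emph{From affine to two-source extractors via approximate duality}, SIAM J. Comput., 44 (2015).
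\bibitem{BDL} A. Bhowmick, Z. Dvir, and S. Lovett, \emph{New bounds for matching vector families}, SIAM J. Comput., 43 (2014).
\bibitem{Bou} J. Bourgain, \emph{More on the sum-product phenomenon in prime fields and its applications}, Int. J. Number Theory, 1 (2005).
\bibitem{CSPW} V. Chandrasekaran, S. Sanghavi, P. A. Parrilo, and A. S. Willsky, \emph{Rank-sparsity incoherence for matrix decomposition}, SIAM J. Optim., 21 (2011); arXiv:0906.2220.
\bibitem{Fri} J. Friedman, \emph{A note on matrix rigidity}, Combinatorica, 13 (1993).
\bibitem{GT} O. Goldreich and A. Tal, \emph{Matrix rigidity of random Toeplitz matrices}, Comput. Complexity, 27 (2018).
\bibitem{GGMT1} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math., 201 (2025).
\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners, and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.
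\bibitem{HMST} Z. Hunter, A. Milojevi\'c, B. Sudakov, and I. Tomon, \emph{Disjoint pairs in set systems and combinatorics of low rank matrices}, preprint, 2024.
\bibitem{JM} A. Jalan and D. Moshkovitz, \emph{Near-optimal Cayley expanders for abelian groups}, in Proc. FSTTCS, 2021.
\bibitem{Lok} S. V. Lokam, \emph{On the rigidity of Vandermonde matrices}, Theoret. Comput. Sci., 237 (2000).
\bibitem{Lov16} S. Lovett, \emph{Communication is bounded by root of rank}, J. ACM, 63 (2016).
\bibitem{Lov17} S. Lovett, \emph{Additive combinatorics and its applications in theoretical computer science}, Theory of Computing Graduate Surveys, 8 (2017).
\bibitem{NN} J. Naor and M. Naor, \emph{Small-bias probability spaces: efficient constructions and applications}, SIAM J. Comput., 22 (1993).
\bibitem{Raz} A. A. Razborov, \emph{On rigid matrices}, manuscript (in Russian), 1989.
\bibitem{SSS} M. A. Shokrollahi, D. A. Spielman, and V. Stemann, \emph{A remark on matrix rigidity}, Inform. Process. Lett., 64 (1997).
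\bibitem{Tao} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput., 19 (2010).
\bibitem{Val} L. G. Valiant, \emph{Graph-theoretic arguments in low-level complexity}, in Proc. MFCS, 1977.
\end{thebibliography}

\end{document}
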